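\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}

\begin{document}

\title{Singular points on planar curves and Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point $(\xi,\zeta)\in\R^2$ is \emph{singular} if, for every $\varepsilon>0$ and all large $Q$, there are integers $z_0,z_1,z_2$ with
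\[1\le z_0\le Q,\qquad \max\{|z_0\xi-z_1|,|z_0\zeta-z_2|\}\le\varepsilon Q^{-1/2}.\]
We prove that the singular points on any $C^2$ graph other than a line segment form a set of Hausdorff dimension at least $1/3$, with equality for almost every vertical translate of the graph. The lower bound already holds for the points whose uniform exponent of approximation exceeds $1/2$.

For the parabola, this settles the question whether the set of real numbers $\xi$ with $\widehat\la_2(\xi)>1/2$ has positive Hausdorff dimension.
\end{abstract}

\keywords{singular vectors, uniform exponents, planar curves, Hausdorff dimension}
\subjclass{11J13, 11J83, 28A78}

\maketitle

\section{Introduction}\label{sec:1}

The theory of uniform Diophantine approximation goes back to Khintchine \cite{Kh} and Jarn\'ik \cite{Ja}. For a point $(\xi,\zeta)\in\R^2$ consider the system
\begin{equation}\label{eq:11}
1\le z_0\le Q,\qquad |z_0\xi-z_1|\le\psi,\qquad |z_0\zeta-z_2|\le\psi
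\end{equation}
in integers $z_0,z_1,z_2$. By Dirichlet's theorem it is solvable with $\psi=Q^{-1/2}$. The point is \emph{singular} if, for every $\varepsilon>0$, it is solvable with $\psi=\varepsilon Q^{-1/2}$ for all large $Q$. The \emph{uniform exponent} $\widehat\la(\xi,\zeta)$ is the supremum of those $\la$ for which it is solvable with $\psi=Q^{-\la}$ for all large $Q$. Thus $\widehat\la>1/2$ implies singularity. Points on rational lines are trivially singular, and all other points are called \emph{totally irrational}.

Cheung \cite{Ch} proved that the set of singular points has Hausdorff dimension $4/3$. His theorem was extended to higher dimensions in \cite{CC} and to the level sets of $\widehat\la$ in \cite{BCC,DFSU}. Kleinbock, Moshchevitin and Weiss \cite{KMW} found totally irrational singular points on analytic manifolds of dimension at least two that lie in no rational hyperplane. Their method does not apply to curves.

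The most studied curve is the parabola, for which one writes $\widehat\la_2(\xi)=\widehat\la(\xi,\xi^2)$. Davenport and Schmidt \cite{DS} showed that $\widehat\la_2(\xi)\le(\sqrt5-1)/2$ for transcendental $\xi$, and Roy \cite{R1} discovered that this bound is attained. Further numbers with $\widehat\la_2>1/2$ were built from Fibonacci and Sturmian products of matrices (cf.~\cite{BL,Po,R2}), and Roy \cite{R3} treated other rational conics. These constructions rely on the symmetries of a conic. As far as we know, it has remained open whether $\{\xi:\widehat\la_2(\xi)>1/2\}$ has positive Hausdorff dimension (see \cite{Bu,BL} for the metric theory), and whether every curve with nonzero curvature, for instance the cubic $(\xi,\xi^3)$ of \cite{LR}, contains a totally irrational singular point.

We answer both questions in the affirmative. For a function $f$ on an open interval, let $\Sg_f$ be the set of $\xi$ such that $(\xi,f(\xi))$ is totally irrational and singular. For $\la>1/2$ put
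\[\Sg_f(\la):=\{\xi\in\Sg_f:\widehat\la(\xi,f(\xi))\ge\la\}.\]

\begin{theorem}\label{th:11}
Let $f$ be a $C^2$ function with $f''\not\equiv0$. For any $s<1/3$ there exists $\la>1/2$ such that $\dim_H\Sg_f(\la)\ge s$. In particular, $\dim_H\Sg_f\ge1/3$.
\end{theorem}

The constant $1/3$ is best possible.

\begin{theorem}\label{th:12}
Let $f$ be a $C^2$ function with $f''\not\equiv0$. Then $\dim_H\Sg_{f+a}=1/3$ for Lebesgue almost every $a\in\R$.
\end{theorem}

Let $\widehat w_2(\xi)$ be the supremum of those $w$ such that, for all large $H$, some nonzero integer polynomial $P$ of degree at most $2$ and height at most $H$ satisfies $|P(\xi)|\le H^{-w}$. For transcendental $\xi$, Jarn\'ik's identity \cite{Ja} states that $\widehat w_2=1/(1-\widehat\la_2)$. So the case $f(\xi)=\xi^2$ of Theorem \ref{th:11} gives the following.

\begin{corollary}\label{cor:13}
$\dim_H\{\xi:\widehat\la_2(\xi)>1/2\}=\dim_H\{\xi:\widehat w_2(\xi)>2\}\ge1/3$.
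\end{corollary}

We do not know whether equality holds for the parabola itself.

As in \cite{Ch,CC}, we construct a tree of rational points, and we study each point through the planar lattice obtained by projecting $\Z^3$ along it. The difficulty is that all these points must lie close to a given curve, at scales where no equidistribution is available. Section \ref{sec:2} sets up coordinates and describes one step in the tree. In Section \ref{sec:3} we build the tree and prove Theorems \ref{th:11} and \ref{th:12}.

\section{Preliminaries}\label{sec:2}

After shrinking its domain, we assume that $f$ is defined on a bounded open interval on which $f,f',f''$ and $1/f''$ are bounded. Constants implied by $O$, $\ll$ and $\asymp$ depend only on $f$ and on the number $\xi_*$ of Lemma \ref{lem:21}. All abscissae that occur will lie in a small neighbourhood of $\xi_*$.

For $\z=(z_0,z_1,z_2)$ we put
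\[
A_\xi(\z):=z_1-\xi z_0,\qquad B_\xi(\z):=z_2-f(\xi)z_0-f'(\xi)A_\xi(\z),
\]
and $E_\xi(\z):=\max\{|z_1-\xi z_0|,|z_2-f(\xi)z_0|\}$. Then
\begin{equation}\label{eq:21}
z_2-z_0f(z_1/z_0)=B_\xi(\z)+O\big(A_\xi(\z)^2/|z_0|\big),\qquad \partial_\xi B_\xi(\z)=-f''(\xi)A_\xi(\z).
\end{equation}

Badziahin and Velani \cite{BV} proved that every $C^2$ planar curve with nonzero curvature contains badly approximable points. Together with Khintchine's transference principle (cf.~\cite[Chapter V]{Ca1}), this gives the next lemma. It is needed only for the root of the tree.

\begin{lemma}\label{lem:21}
There exists $\xi_*$ such that $E_{\xi_*}(\z)\gg|z_0|^{-1/2}$ for all $\z\in\Z^3$ with $z_0\ne0$, and $|P\cdot(1,\xi_*,f(\xi_*))|\gg|P|^{-2}$ for all nonzero $P\in\Z^3$.
\end{lemma}

We will freely use Dirichlet's theorem and the following standard facts (cf.~\cite{Ca2}).

\begin{lemma}\label{lem:22}
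Let $\Lambda\subset\R^n$ be a lattice of covolume $1$.
\begin{itemize}
\item[{\rm(i)}] A compact symmetric convex body of volume $V$ contains at least $2^{-n}V$ points of $\Lambda$. If $V\ge2^n$, it contains a nonzero one.
\item[{\rm(ii)}] If $n=2$, a shortest nonzero vector $\e$ satisfies $|\e|\ll1$ and belongs to a basis $\e,\e'$ with $|\e'|\ll1/|\e|$. Any primitive vector of length less than $1$ is shortest.
\item[{\rm(iii)}] If $n=2$ and $[-V,V]^2$ contains two independent vectors of $\Lambda$, then it contains $O(V^2)$ points of $\Lambda$.
\end{itemize}
\end{lemma}

By a \emph{point} we now mean a primitive vector $\x\in\Z^3$ of \emph{height} $x_0>0$. We set
\[
\xi_\x:=x_1/x_0,\qquad \De_\x:=|x_2-x_0f(\xi_\x)|,\qquad \si_\x:=\De_\x/x_0,
\]
so that $E_\xi(\x)\ll\De_\x+x_0|\xi-\xi_\x|$. The point is \emph{regular} if $\De_\x\ge1/x_0$. In that case we define
\[
T_\x:=\De_\x^{-2},\qquad R_\x:=(T_\x/x_0)^{1/2},\qquad I_\x:=[\xi_\x-10\si_\x,\ \xi_\x+10\si_\x].
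\]
Note that $\si_\x=R_\x^2T_\x^{-3/2}$. Roughly speaking, $\x$ improves on Dirichlet's theorem for $\xi\in I_\x$ and $x_0\le Q\le T_\x$. We write $2I_\x$ for the concentric interval of twice the length.

The \emph{coordinates} of a vector $\z$ at a regular point $\x$ are
\begin{equation}\label{eq:22}
t:=\frac{B_{\xi_\x}(\z)}{B_{\xi_\x}(\x)},\qquad u:=\frac{z_0/x_0-t}{R_\x},\qquad v:=\sqrt{x_0}\,A_{\xi_\x}(\z).
\end{equation}
The map $\z\mapsto(u,v,t)$ has determinant $\pm1$ and sends $\x$ to $(0,0,1)$. Hence the \emph{projections} $\bar\z:=(u,v)$ of integer vectors form a lattice $\Lambda_\x\cong\Z^3/\Z\x$ of covolume $1$. Let $\ell_\x$ be the length of its shortest nonzero vector. We call
\[\rho_\x:=R_\x\ell_\x\]
the \emph{reserve} of $\x$. Thus $\rho_\x\ll R_\x$. For an irregular point we put $R_\x=\rho_\x=\infty$.

The map $\bar\z\mapsto\x\wedge\z$ identifies $\Lambda_\x$ with $\x^\perp\cap\Z^3$. Computing the vector product in the coordinates $(z_0,A_{\xi_\x},B_{\xi_\x})$, we find for regular $\x$ with $\De_\x\le1$ that
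\begin{equation}\label{eq:23}
|\x\wedge\z|\asymp\sqrt{x_0}\,|\bar\z|,\qquad\textrm{and so}\qquad
\rho_\x\asymp\frac{\min\{|P|:0\ne P\in\x^\perp\cap\Z^3\}}{x_0\De_\x}.
\end{equation}

Next we fix the parameters. Let
\[M:=10^5\cdot40^{10},\qquad 0<\de<(10^4M)^{-1},\qquad \kappa:=\de^2/(10M).\]
Each step of the construction involves a number $T$, sufficiently large in terms of $f,\xi_*,\de$, and a number $r$ with $T^{\de/2}\le r\le T^{2\de}$. We write
\[K:=T^\kappa,\qquad W:=r^{1/1000}.\]
Then $K^{100}\le W$ and $r^M\le T^{1/5000}$. The symbol $o(\cdot)$ refers to $T\to\infty$. In the lemmas that involve $T$, all points satisfy $\De_\x\le T^{-1/2}$ and all integer vectors have norm at most $T^{10}$. This will be so in every application.

The following sieve lemma lets us make projections primitive at a small cost.

\begin{lemma}\label{lem:23}
Let $\x$ be regular, and let $\z_1,\z_2\in\Z^3$ have independent projections. There exist $\bb_1,\bb_2\in\Z^3\cap([0,1]\z_1+[0,1]\z_2)$ such that, for any $\z\in\Z^3$, the vector $\z+i\bb_1+j\bb_2$ has primitive projection for some integers $1\le i,j\le K$.
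\end{lemma}

\begin{proof}
The parallelogram contains a basis $\bb_1,\bb_2$ of $\Z^3\cap(\R\z_1+\R\z_2)$. These vectors are independent modulo every prime, so no prime divides both $\bar\bb_1$ and $\bar\bb_2$ in $\Lambda_\x$.

Let $1\le N\le T^{O(1)}$, and forbid one residue class modulo each prime factor of $N$. By inclusion and exclusion, at least $K\varphi(N)/N-2^{\omega(N)}\ge2$ integers in $[1,K]$ remain, where $\omega(N)$ is the number of prime factors. Hence we can choose $j$ such that $\mathbf c:=\bar\z+j\bar\bb_2$ is not parallel to $\bar\bb_1$ and is not divisible by any prime dividing $\bar\bb_1$. A prime dividing $\mathbf c+i\bar\bb_1$ divides $\det(\mathbf c,\bar\bb_1)\ne0$ but not $\bar\bb_1$, so it determines the residue class of $i$. The same sieve now yields $i$.
\end{proof}

A primitive vector $\z$ is a \emph{successor} of a regular point $\x$ if its coordinates at $\x$ satisfy
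\[
R_\x u\ge K,\qquad u^2+v^2\le K^{-1/2}R_\x u,\qquad |t|\le1/K.
\]
It is \emph{transversal} if $|v|\le4u$. If $\rho_\x\ge K^2$, then every primitive vector with $|v|\le4u$, $0<u\ll R_\x/K$ and $|t|\le1/K$ is a transversal successor, because $R_\x u\gg\rho_\x$.

We say that $Q$ is \emph{covered at $\xi$} if $QE_\xi(\z)^2\le K^{-1/3}$ for some $\z\in\Z^3$ with $1\le z_0\le Q$.

\begin{lemma}\label{lem:24}
Let $\z$ be a successor of $\x$, let $\tau\ge\max\{|t|,\De_\x\}$, and let $\bar\z$ be $n$ times a primitive vector of $\Lambda_\x$.
\begin{itemize}
\item[{\rm(i)}] We have $z_0=(1+o(1))x_0R_\x u\in[2x_0,T_\x]$ and $\De_\z\ll\tau\De_\x$. Moreover,
\[\xi_\z-\xi_\x=(1+o(1))\,\si_\x v/u\quad\textrm{and}\quad|\xi_\z-\xi_\x|\le x_0^{-3/2}.\]
\item[{\rm(ii)}] We have $R_\z\gg\tau^{-1}(R_\x/u)^{1/2}$ and $\rho_\z\gg1/(n\tau)$.
\item[{\rm(iii)}] If $|\xi-\xi_\z|\ll\si_\x$, then every $Q\in[x_0,z_0]$ is covered at $\xi$.
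\item[{\rm(iv)}] If $|v|\le2u$ and $\z$ is regular, then a shortest vector $(u',v')$ of $\Lambda_\z$ satisfies $|v'|\le3|u'|$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{eq:22}) we have $z_0=x_0(R_\x u+t)$ and $\xi_\z-\xi_\x=v/(\sqrt{x_0}z_0)$. The error term in (\ref{eq:21}) at $\xi=\xi_\x$ is $v^2/(x_0z_0)\ll x_0^{-2}\le\De_\x^2$. This gives (i) and the bound for $R_\z$. For (iii) we use $\x$ itself:
\[
z_0E_\xi(\x)^2\ll x_0R_\x u\,\De_\x^2(1+v^2/u^2)=\frac{u^2+v^2}{R_\x u}\le K^{-1/2}.
\]

Now let $\z$ be regular. The vector $(\x\wedge\z)/n$ is primitive and orthogonal to $\z$. By (\ref{eq:23}) it corresponds to a vector of $\Lambda_\z$ of length $\asymp|\bar\z|/(n\sqrt{R_\x u})=o(1)$, which is therefore shortest. Multiplying this length by $R_\z$ completes (ii).

This shortest vector is parallel to the projection of $\x$ at $\z$. If $|v|\le2u$, then $|B_{\xi_\z}(\x)|=(1+o(1))\De_\x$ by (\ref{eq:21}). By (\ref{eq:22}) the two coordinates of that projection have absolute values $(1+o(1))\sqrt{z_0}\De_\x$ and $(1+o(1))\sqrt{z_0}\De_\x|v|/u$. This proves (iv).
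\end{proof}

A \emph{chain} is a sequence of points $\w_0,\ldots,\w_k$, with $k\ge0$, in which each point is a successor of the preceding one, $\w_1$ is transversal, and $|\xi_{\w_{i+2}}-\xi_{\w_{i+1}}|\le\si_{\w_i}$ for all $i\le k-2$. Since $\si_{\w_{i+1}}=o(\si_{\w_i})$, the last condition is automatic when $\w_{i+2}$ is transversal. By Lemma \ref{lem:24} every chain satisfies $|\xi_{\w_k}-\xi_{\w_0}|\le7\si_{\w_0}$, and for $k\ge1$,
\begin{equation}\label{eq:24}
\textrm{every }Q\in[(\w_0)_0,(\w_k)_0]\textrm{ is covered at }\xi\quad\textrm{whenever}\quad|\xi-\xi_{\w_k}|\le\si_{\w_{k-1}}.
\end{equation}

\section{Proofs of Theorems \ref{th:11} and \ref{th:12}}\label{sec:3}

\subsection{Many successors.}

A point with a large reserve has many successors, each with a slightly smaller guaranteed reserve. This count is responsible for the value $1/3$.

\begin{lemma}\label{lem:31}
Let $\x$ be regular and $r/K^{24}\le r_0\le\min\{r,\rho_\x\}$. There exist a number $Z$ with $K^4T_\x/r_0\ll Z\le T_\x/K^2$ and a set $\Y$ of at least $Z/(x_0r_0)$ successors of $\x$ with the following properties.
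\begin{itemize}
\item[{\rm(i)}] Each $\y\in\Y$ has primitive projection, and its coordinates satisfy $|v|\le2u$, $u\ll R_\x/K^2$ and $|t|\le K^8/r_0$.
\item[{\rm(ii)}] Each $\y\in\Y$ satisfies $y_0\asymp Z$, $\De_\y\le K^8\De_\x/r_0$ and $\rho_\y\ge r_0/K^8$.
\item[{\rm(iii)}] The numbers $\xi_\y$, $\y\in\Y$, are at least $\De_\x/Z$ apart.
\end{itemize}
\end{lemma}

\begin{proof}
Write $R=R_\x$ and $\tau=K^6/r_0$. Let $\mathcal C$ be the set of integer vectors with
\[0<u\le R/K^3,\qquad |v|\le u,\qquad |t|\le\tau.\]
By Lemma \ref{lem:22} (ii) the cone $|v|\le u$ contains two independent vectors of $\Lambda_\x$ of length $\ll1/\ell_\x\le R/r_0$. By Dirichlet's theorem each has a multiple, by a positive integer at most $1/\tau$, that lifts to a vector with $|t|\le\tau$. This gives $\z_1,\z_2\in\mathcal C$ with independent projections.

Choose $\p\in\mathcal C$ with the largest $u$-coordinate, and call that coordinate $V$. The box
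\[|u|\le R/K^3,\qquad |v|\le V,\qquad|t|\le\tau\]
contains at least $K^3RV/r_0$ integer vectors. By the maximality of $V$, all of them satisfy $|u|\le V$. Their projections are distinct, so Lemma \ref{lem:22} (iii) gives $V\gg K^3R/r_0$. Hence $Z:=x_0RKV$ lies in the stated range.

For each integer vector $\z$ of the box, Lemma \ref{lem:23} provides a vector
\[\y=\z+\lceil K\rceil\p+i\bb_1+j\bb_2,\qquad 1\le i,j\le K,\]
with primitive projection. We obtain at least $KRV/r_0=Z/(x_0r_0)$ distinct vectors $\y$. They satisfy $u\asymp KV$, $|v|\le u+2V\le2u$ and $|t|\ll K\tau$. Thus (i) holds, and (ii) follows from Lemma \ref{lem:24}.

Distinct $\y,\y'\in\Y$ have independent projections, so $|vu'-v'u|\ge1$. Therefore
\[
|\xi_\y-\xi_{\y'}|=\frac{\sqrt{x_0}\,|R(vu'-v'u)+vt'-v't|}{y_0y_0'}\gg\frac{\sqrt{x_0}R}{Z^2}=\frac{T_\x}{Z}\cdot\frac{\De_\x}{Z},
\]
which proves (iii).
\end{proof}

\subsection{Restoring the reserve.}

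Each use of Lemma \ref{lem:31} costs a factor $K^8$ of the reserve, so from time to time the reserve must be increased. We first do this when $R_\y$ is large.

\begin{lemma}\label{lem:32}
Let $\y$ be a successor of some point, with $|v|\le2u$. Suppose that $\rho_\y\ge r^{3/4}$ and $R_\y\ge rW^2$. Then $\y$ or a transversal successor of $\y$ has reserve at least $rW$.
\end{lemma}

\begin{proof}
We may assume $\rho_\y<rW$, so that $\y$ is regular. We use coordinates at $\y$ and drop the subscript. By Lemma \ref{lem:24} (iv) there is a shortest vector $\e$ in the cone $|v|\le3u$. Complete it to a basis $\e,\e'$ with $|\e'|\ll1/\ell$. After adding $O(\ell^{-2})$ copies of $\e$ to $\e'$, we may assume that $\e'+s\e$ lies in the cone $|v|\le4u$ for all $|s|\le\ell^{-2}$.

Write projections as $b\e+c\e'$, and put
\[C:=\rho/K^3,\qquad G:=rWK^2,\qquad N_i:=(G/C)^i\quad(i=1,2).\]
Then $N_1\le N_2\le R^2/\rho^2=\ell^{-2}$. By Lemma \ref{lem:22} (i) there are nonzero integer vectors $\z_1,\z_2$ such that $\z_i$ satisfies
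\[|b|\le N_i,\qquad 0\le c\le C,\qquad |t|\le1/(N_iC)\le1/G.\]

Case (I). Some $\z_i$ has $c\ge1$. Then it satisfies $|v|\le4u$ and $u\ll C/\ell=R/K^3$. By Dirichlet's theorem there is also a vector with projection $b\e$, where $1\le b\le G$, and with $|t|\le1/G$. It has $u\le G\ell\le R/K^3$. Lemma \ref{lem:23}, applied to these two vectors and $\z=0$, gives a transversal successor with primitive projection and $|t|\ll K/G$. Its reserve is $\gg G/K=rWK$.

Case (II). Both vectors have $c=0$. Their determinant in the coordinates $(b,t)$ is an integer of absolute value at most $2G/C^2<1$. So they are multiples of one primitive vector, which satisfies $1\le b\le N_1$ and $|t|\le1/(N_2C)$. It is a transversal successor, since $u\le N_1\ell\le R/\rho$. Its reserve is $\gg N_2C/N_1=G$.
\end{proof}

In general, the vectors given by Minkowski's theorem may lie in the direction of the curve, and then they need not be successors. The next proof shows that if this happens at two consecutive points, the two vectors can be combined into a useful one.

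\begin{lemma}\label{lem:33}
Let $\y$ be one of the successors given by Lemma \ref{lem:31} with $r_0=r$. Then there is a chain of at most five points that starts at $\y$ and ends at a point of reserve at least $rW$.
\end{lemma}

\begin{proof}
Suppose that there is no such chain. Put $\y_0:=\y$. For $j=0,1,2$ let $\y_{j+1}$ be a successor of $\y_j$ given by Lemma \ref{lem:31} with $r_0=r/K^{8j+8}$. This is possible, because by Lemma \ref{lem:32} each of these points is regular with $R_{\y_j}<rW^2$. We abbreviate the subscript $\y_j$ to $j$, and denote the height of $\y_j$ by $X_j$. Then
\begin{equation}\label{eq:31}
r/W\le R_j\le rW^2\quad\textrm{and}\quad \ell_j\ge W^{-3}.
\end{equation}
Moreover $\De_{j+1}\le W\De_j/r$ and $X_{j+1}\le T_j$. Together with $R_{j+1}\le rW^2$, this gives
\begin{equation}\label{eq:32}
T_j/W^6\le X_{j+1}\le T_j\quad\textrm{and}\quad\De_{j+1}\ge\De_j/(rW^2).
\end{equation}

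We claim that for $j=1,2$ there is a primitive vector $\z_j$ whose coordinates at $\y_j$ satisfy
\begin{equation}\label{eq:33}
|u|\le W^{10}/r,\qquad W^{-4}\le|v|\le4W^4,\qquad|t|\le W^{13}/r^2.
\end{equation}
For $s=0$ and $s=1$, Lemma \ref{lem:22} (i) gives a primitive vector with
\[0\le u\le r/W^2,\qquad|v-su|\le W^4,\qquad|t|\le1/(rW^2).\]
If both vectors had $u\ge3W^4$, their projections would be independent and would lie in the cone $|v|\le2u$. Lemmas \ref{lem:23} and \ref{lem:24} would then give a transversal successor of $\y_j$ with reserve $\gg rW^2/K$, contrary to our assumption. So one of the two vectors, say $\z_j$, satisfies $0\le u\le3W^4$ and $|v|\le4W^4$.

Suppose that $|t(\z_j)|>W^{13}/r^2$. By Lemma \ref{lem:31} and (\ref{eq:32}), the coordinates of $\y_{j+1}$ satisfy
\[r/W^7\ll u\ll R_j/K^2,\qquad|v|\le2u,\qquad|t|\le W/r.\]
Hence there is an integer $m$ with $|m|\le r/W^{12}$ such that $\p:=\y_{j+1}+m\z_j$ has $|t(\p)|\le|t(\z_j)|$. Here $|m\bar\z_j|\ll r/W^8=o(u(\y_{j+1}))$. The projections of $\p$ and $\z_j$ are independent, because $\bar\y_{j+1}$ is primitive and longer than $\bar\z_j\ne0$. Apply Lemma \ref{lem:23} to these two vectors with $\z=\p$. We get a transversal successor with primitive projection and $|t|\ll K/(rW^2)$, again a contradiction. Thus $|t(\z_j)|\le W^{13}/r^2$.

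Suppose that $u(\z_j)>W^{10}/r$. Then $R_ju\ge W^9$, so $\z_j$ is a successor of $\y_j$. In Lemma \ref{lem:24} we have $n\ll W^7$, so its reserve is $\gg r^2/W^{20}$. It extends the chain $\y_0,\ldots,\y_j$, since
\[|\xi_{\z_j}-\xi_j|\le X_j^{-3/2}\le W^9T_{j-1}^{-3/2}\le\si_{j-1}.\]
This contradiction shows that $u(\z_j)\le W^{10}/r$. Now $|v|\ge W^{-4}$ by (\ref{eq:31}), and (\ref{eq:33}) is proved.

We compare $\z_1$ and $\z_2$. Put $S:=T_1$. By (\ref{eq:22}) and (\ref{eq:31})--(\ref{eq:33}),
\begin{align*}
|(\z_1)_0|&\ll W^{12}X_1,& r/W^5\le S^{1/2}|A_{\xi_1}(\z_1)|&\ll rW^6,& S^{1/2}|B_{\xi_1}(\z_1)|&\le W^{13}/r^2,\\
|(\z_2)_0|&\ll W^{12}S,& S^{1/2}|A_{\xi_2}(\z_2)|&\ll W^7,& S^{1/2}|B_{\xi_2}(\z_2)|&\le W^{14}/r^3.
\end{align*}
We have $|\xi_2-\xi_1|\le3\si_1$. So exchanging $\xi_1$ and $\xi_2$ changes $A(\z_j)$ by at most $3\si_1|(\z_j)_0|$. By (\ref{eq:21}) it changes $B(\z_j)$ by at most $r^6S^{-2}$, which is negligible.

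It follows that the coordinates of $\z_2$ at $\y_1$ satisfy
\[|t|\ll W^{14}/r^3,\qquad u=R_1(\z_2)_0/S-t/R_1,\qquad|v|\le3|u|+O(W^8/r).\]
Since $\ell_1\ge W^{-3}$, we get $|v|\le4|u|$. If $|(\z_2)_0|\le S/K$, then $\pm\z_2$ is a transversal successor of $\y_1$ with $n\le rW^5$, and its reserve is $\gg r^2/W^{19}$. This is excluded, so $|(\z_2)_0|>S/K\ge X_2/K$.

From now on we use coordinates at $\y_2$. The last inequality gives $|u(\z_2)|\ge1/(rW^3)$, while the estimates for $\z_1$ give
\[
|u(\z_1)|\ll W^{16}/r^2,\qquad r/W^8\ll|v(\z_1)|\ll rW^6,\qquad|t(\z_1)|\ll W^{15}/r.
\]
Let $k:=\lceil W^{20}\rceil$, and let $m$ be an integer nearest to $kv(\z_1)/v(\z_2)$. Then $rW^8\ll|m|\ll rW^{30}$, and the vector $k\z_1-m\z_2$ satisfies
\[W^5\ll|u|\ll W^{40},\qquad|v|\le2W^4,\qquad|t|\ll W^{43}/r.\]
Let $\z$ be the primitive vector proportional to it with $u>0$. This is a successor of $\y_2$ with $|v|\le u$ and $n\ll W^{43}$. By Lemma \ref{lem:24} we have $\rho_\z\gg r/W^{86}$ and $R_\z\gg r^{3/2}/W^{64}$. As $W=r^{1/1000}$, Lemma \ref{lem:32} applies to $\z$. It produces a chain of the required kind, which is the final contradiction.
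\end{proof}

\subsection{Points very close to the curve.}

So far we have only upper bounds for $\De_\y$. A point that is too close to the curve has too short an interval, and a point on the curve has none. However, two such points span a rational line that stays close to the curve, and we can move along that line instead.

\begin{lemma}\label{lem:34}
Let $\x$ be regular with $T_\x=T\ge x_0$, and let $r^7\le U\le r^{M/20}$. Let $\z,\z'$ be points with heights in $[T/U,TU]$ and abscissae in $I_\x$ such that
\[
\De_\z,\De_{\z'}\le T^{-1/2}U^{-20}\quad\textrm{and}\quad U^{-1}\le T^{3/2}|\xi_\z-\xi_{\z'}|\le U.
\]
Let $J$ be the closed interval with centre $\xi_\z$ and radius $T^{-3/2}U^{-5}$. Then there is a finite set of regular points $\y$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] We have $\rho_\y\gg U$, $y_0\ge TU$ and $TU^{16}\le T_\y\le T^3$.
\item[{\rm(ii)}] The intervals $2I_\y$ are disjoint subsets of $J$, and $\sum_\y|I_\y|\ge T^{-3/2}U^{-7}$.
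\item[{\rm(iii)}] Every $Q\in[z_0,y_0]$ is covered at every $\xi\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P=(p_0,p_1,p_2)$ be a primitive vector orthogonal to $\z$ and $\z'$. Put $H:=|p_2|$ and $\Gamma:=P^\perp\cap\Z^3$. The first two entries of the vectors in $\Gamma$ form a lattice of covolume $H$. Hence
\[0<H\le z_0z_0'|\xi_\z-\xi_{\z'}|\le T^{1/2}U^3.\]
Let $g(\xi):=-(p_0+p_1\xi)/p_2$ and $h:=f-g$. Then $|h|\le T^{-3/2}U^{-19}$ at $\xi_\z$ and at $\xi_{\z'}$. Since $T^{-3/2}\le\si_\x\le1/T$, the mean value theorem gives
\[|h'|\ll U^{-18}\quad\textrm{and}\quad|h|\ll U^{-18}\si_\x\quad\textrm{on }2I_\x.\]
In particular $|P|\asymp H$. Furthermore,
\[|P\cdot\x|=H|x_2-x_0g(\xi_\x)|=(1+o(1))H\De_\x.\]
This integer is nonzero, so $\x\notin\Gamma$ and $H\gg T^{1/2}$.

Put $d:=\max_J|h|$. As $|h''|\asymp1$, we have $|J|^2\ll d\ll T^{-3/2}U^{-19}$, and $|h'|\ll d/|J|$ on $J$. So $|h|\ge d/2$ on an interval $J'\subset J$ whose length and whose distance from the endpoints of $J$ are $\gg|J|$. Define
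\[Y:=(H/(dU))^{1/2}\gg TU^9.\]
We take all primitive $\y\in\Gamma$ with $Y\le y_0\le2Y$ and $\xi_\y\in J'$.

For these points $\si_\y=|h(\xi_\y)|\asymp d$. Thus $y_0\De_\y\asymp H/U$, so $\y$ is regular. Also $T_\y\asymp U/(Hd)$, which lies in the stated range. Since $|P|=o(\sqrt Y)$, the vector $P$ corresponds to a shortest vector of $\Lambda_\y$, and $\rho_\y\asymp U$ by (\ref{eq:23}). This proves (i).

The numbers $\xi_\y$ are at least $H/(4Y^2)=dU/4$ apart, and $d=o(|J|)$. So the intervals $2I_\y$ are disjoint and lie in $J$. To count them, use the coordinates
\[\big(y_0/Y,\ A_{\xi_\z}(\y)/(Y|J|)\big)\]
on $P^\perp$. The region under consideration contains a disc of radius $\gg1$. The lattice $\Gamma$ has covolume $dU/|J|$, and it contains the independent vectors $\z,\z'$ of length $\ll TU^7/Y=o(1/K)$. Hence the concentric disc of half the radius contains $\gg|J|/(dU)$ lattice points. Applying Lemma \ref{lem:23} to $\x,\z,\z'$ and each of these, we obtain $\gg|J|/(dUK^2)$ primitive vectors in the region. This proves (ii).

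Finally, let $\xi\in J$. We have $E_\xi(\z)\ll T^{-1/2}U^{-4}$, so $\z$ covers every $Q\in[z_0,TU^7]$. For $TU^7\le Q\le2Y$, Minkowski's theorem gives $\w\in\Gamma$ with $1\le w_0\le Q$ and $|A_\xi(\w)|\le H/Q$. Then $E_\xi(\w)\ll H/Q+Qd$, and therefore
\[QE_\xi(\w)^2\ll H^2/Q+Y^3d^2\ll1/U.\]
This proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{th:11}.}

A \emph{node} is a pair $(\x,r)$, where $\x$ is a regular point, $T_\x^{\de/2}\le r\le T_\x^{2\de}$ and $\rho_\x\ge r$. We put
\[\Phi(\x,r):=T_\x^{1+\de}r^M.\]
Up to a constant, this quantity will bound the density of our measure on $I_\x$.

\begin{lemma}\label{lem:35}
There exist nodes with $T_\x$ arbitrarily large and $\xi_\x$ arbitrarily close to $\xi_*$.
\end{lemma}

\begin{proof}
Write $A=A_{\xi_*}$ and $B=B_{\xi_*}$. For large $Q$ the box
\[|z_0|\le Q,\qquad|A(\z)|\le Q^{-9/20},\qquad|B(\z)|\le Q^{-11/20}\]
contains a primitive vector, and by Lemma \ref{lem:21} any such vector has $|z_0|\gg Q^{9/10}$. Each vector lies in the box for a compact interval of values of $Q$, and these intervals form a locally finite family. By connectedness there are arbitrarily large $Q$ for which the box contains two independent points $\x,\x'$. Then $|\x\wedge\x'|\ll Q^{11/20}$, and Lemma \ref{lem:21} gives
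\[Q^{-11/10}\ll|(\x\wedge\x')\cdot(1,\xi_*,f(\xi_*))|=|A(\x)B(\x')-A(\x')B(\x)|.\]
So we may assume that $|B(\x)|\gg Q^{-13/20}$. By (\ref{eq:21}) we have $Q^{-13/20}\ll\De_\x\ll Q^{-11/20}$, and $\x$ is regular.

If $P$ is a nonzero integer vector orthogonal to $\x$, then
\[|P|^{-2}\ll|P\cdot(1,\xi_*,f(\xi_*))|\ll|P|Q^{-9/20}/x_0.\]
By (\ref{eq:23}) it follows that $\rho_\x\gg x_0^{-2/3}Q^{7/10}\ge Q^{1/30}$. Hence $(\x,T_\x^\de)$ is a node.
\end{proof}

\begin{lemma}\label{lem:36}
Let $(\x,r)$ be a node with $T:=T_\x$ sufficiently large. There exist finitely many nodes $(\y,r_\y)$, called its children, and positive weights $p_\y$ with sum $1$, such that the following hold.
\begin{itemize}
\item[{\rm(i)}] The intervals $2I_\y$ are disjoint subsets of $I_\x$, and $|I_\y|\le rT^{-3/2}$.
\item[{\rm(ii)}] We have $y_0\ge2x_0$ and $T\le T_\y\le T^3$. Every $Q\in[x_0,y_0]$ is covered at every $\xi\in I_\y$.
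\item[{\rm(iii)}] The ratio $\gamma_\y:=p_\y|I_\x|/|I_\y|$ satisfies $\gamma_\y\le r^M$ and $\gamma_\y\le\Phi(\y,r_\y)/\Phi(\x,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ and $\Y$ be given by Lemma \ref{lem:31} with $r_0=r$. Then
\begin{equation}\label{eq:34}
\#\Y\ge Z/(x_0r)\gg K^4R_\x^2/r^2\gg K^4.
\end{equation}
The abscissae of the points of $\Y$ lie within $3\si_\x$ of $\xi_\x$ and are at least $\De_\x/Z\ge T^{-3/2}$ apart. For $\y\in\Y$ we have $\si_\y=o(\De_\x/Z)$ and $\si_\y\ll K^4T^{-3/2}$. The intervals constructed from a given $\y\in\Y$ will lie within $O(\si_\y)+o(T^{-3/2})$ of $\xi_\y$. Thus (i) will follow from these facts and Lemma \ref{lem:34} (ii).

Let $\Y'$ be the set of $\y\in\Y$ with $\De_\y\le\De_\x r^{-140}$. There are three cases.

Case (I). $r\ge T^\de$ and $\#\Y'\le\#\Y/2$. The children are the pairs $(\y,r/K^8)$ with $\y\in\Y\setminus\Y'$, taken with equal weights. They are nodes, because $y_0\ge T/r$ and $T\le T_\y\le Tr^{280}$. Property (ii) follows from Lemma \ref{lem:24}. By (\ref{eq:34}),
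\[
\gamma_\y\ll\frac{x_0r}{Z}\cdot\frac{\De_\x/x_0}{\De_\y/Z}=\frac{r\De_\x}{\De_\y}\le\min\Big\{r^{141},\ K^8\,\frac{T_\y}{T}\Big\}.
\]
Since $T_\y/T\ge r^2/K^{16}\ge T^\de$, we have $(T_\y/T)^\de\ge K^{10M}$. This exceeds $K^{8M+9}$, and (iii) follows.

Case (II). $r\ge T^\de$ and $\#\Y'>\#\Y/2$. Order $\Y'$ by abscissa and split it into pairs of consecutive points. At most $6R_\x^2/r^2$ pairs have abscissae more than $r^2T^{-3/2}$ apart. We discard them, and by (\ref{eq:34}) at least $R_\x^2/r^2$ pairs remain. Apply Lemma \ref{lem:34} with $U=r^7$ to each remaining pair.

The children are the resulting points $\y$, with $r_\y:=\max\{r,T_\y^\de\}$. They are nodes, since $r_\y\le T^{3\de}\le r^6$ and $\rho_\y\gg U$. Property (ii) follows from (\ref{eq:24}) and Lemma \ref{lem:34}. Give all pairs the same weight, and divide the weight of a pair among its children in proportion to $|I_\y|$. As $|I_\x|=20R_\x^2T^{-3/2}$, we obtain
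\begin{equation}\label{eq:35}
\gamma_\y\le20r^2U^7\le U^8.
\end{equation}
This implies (iii), because $T_\y/T\ge U^{16}$ and $r_\y\ge r$.

Case (III). $r<T^\de$. Form pairs as in Case (II), but from the whole of $\Y$, and give them equal weights. Fix a pair, and take the two chains given by Lemma \ref{lem:33}. They contain at most ten points. Hence for one of the eleven numbers
\[U=r^{7\cdot40^j},\qquad 0\le j\le10,\]
no point $\w$ of these chains has $\De_\x/\De_\w\in(U^{1/2},U^{20})$. Call $\w$ \emph{deep} if $\De_\w\le\De_\x U^{-20}$. A point of the chains that is not deep is regular, with $T\le T_\w\le TU$ and $\si_\w\ge\De_\w^3\ge(TU)^{-3/2}$. Note also that each chain remains a chain when $\x$ is put in front of it.

Suppose that both chains contain a deep point, and let $\z,\z'$ be the first ones. Their heights lie in $[T/r,TU]$ by Lemma \ref{lem:24} (i), and $1/2\le T^{3/2}|\xi_\z-\xi_{\z'}|\le2r^2$. So Lemma \ref{lem:34} applies. By (\ref{eq:24}) every $Q\in[x_0,z_0]$ is covered on $J$. We define the children of this pair, and verify (ii) and (iii), exactly as in Case (II).

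Otherwise one of the chains has no deep point. Let $\w$ be its last point, and let $(\w,rW)$ be the only child of the pair. It is a node, since $\rho_\w\ge rW$ and
\[T_\w^{\de/2}\le(TU)^{\de/2}\le rW\le T^{2\de}\le T_\w^{2\de}.\]
Property (ii) follows from (\ref{eq:24}). As $|I_\w|\ge(TU)^{-3/2}$, the bound (\ref{eq:35}) holds again. Finally $U^8\le W^M\le\Phi(\w,rW)/\Phi(\x,r)$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:11}]
Start from a node given by Lemma \ref{lem:35} and apply Lemma \ref{lem:36} repeatedly. Let $\mathcal K$ be the compact set of numbers that lie in an interval $I_\x$ of every generation. Let $\mu$ be the probability measure on $\mathcal K$ with $\mu(I_\y)=p_\y\mu(I_\x)$ whenever $\y$ is a child of $\x$.

Take $\xi\in\mathcal K$. Every large $Q$ lies in $[x_0,y_0]$ for some node $\x$ and some child $\y$ with $\xi\in I_\y$. Then $Q\le T_\y\le T_\x^3$ and $Q$ is covered at $\xi$. So some $\z\in\Z^3$ with $1\le z_0\le Q$ satisfies
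\[QE_\xi(\z)^2\le T_\x^{-\kappa/3}\le Q^{-\kappa/9}.\]
Hence $\widehat\la(\xi,f(\xi))\ge\la:=1/2+\kappa/18$. Each rational line meets the graph of $f$ in at most two points. Therefore all but countably many elements of $\mathcal K$ belong to $\Sg_f(\la)$.

It remains to estimate $\dim_H\mathcal K$. By Lemma \ref{lem:36} (iii) we have $\mu(I_\x)/|I_\x|\le C\Phi(\x,r)$ for every node, where $C$ depends only on the root. Using the bound $\gamma\le r^M$ for two further generations, we get
\begin{equation}\label{eq:36}
\mu(I_\z)\le C\,T_\x^{1+11M\de}|I_\z|\quad\textrm{for every child or grandchild }\z\textrm{ of }\x.
\end{equation}
Together with Lemma \ref{lem:36} (i), this shows that $\mu$ has no atoms.

Let $L$ be a short interval with distinct endpoints in $\mathcal K$. Let $\y$ be the last node with $L\subset I_\y$, and let $\x$ be its parent. Then $L$ meets the intervals of at least two children of $\y$. The doubled intervals are disjoint, so every child $\z$ of $\y$ with $I_\z\cap L\ne\emptyset$ satisfies $|I_\z|\le2|L|$. Thus these intervals have total length at most $5|L|$. Moreover $|L|\le|I_\y|\le T_\x^{-3/2+2\de}$. By (\ref{eq:36}) we conclude that
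\[
\mu(L)\le5C\,T_\x^{1+11M\de}|L|\le5C|L|^{s(\de)},\qquad\textrm{where}\quad s(\de):=1-\frac{1+11M\de}{3/2-2\de}.
\]
The mass distribution principle (cf.~\cite[Chapter 4]{Fa}) gives $\dim_H\Sg_f(\la)\ge s(\de)$. Since $s(\de)\to1/3$ as $\de\to0$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:12}.}

\begin{proof}[Proof of Theorem \ref{th:12}]
Here $f$ is taken on its original domain. By Theorem \ref{th:11} we have $\dim_H\Sg_{f+a}\ge1/3$ for every $a$.

Let $F$ be the set of pairs $(\xi,a)$ such that $(\xi,f(\xi)+a)$ is singular. It is a locally Lipschitz image of a set of singular points, so $\dim_HF\le4/3$ by Cheung's theorem \cite{Ch}. By Marstrand's slicing inequality (cf.~\cite[Corollary 7.10]{Fa}), almost every horizontal slice of $F$ has dimension at most $\max\{0,\dim_HF-1\}\le1/3$. The slice at height $a$ contains $\Sg_{f+a}$, and this completes the proof.
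\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} D. Badziahin and S. Velani, Badly approximable points on planar curves and a problem of Davenport, \emph{Math. Ann.} 359 (2014), 969--1023.

\bibitem{Bu} Y. Bugeaud, Exponents of Diophantine approximation, in \emph{Dynamics and Analytic Number Theory}, London Math. Soc. Lecture Note Ser. 437, Cambridge Univ. Press, 2016, 96--135.

\bibitem{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, Hausdorff dimension and uniform exponents in dimension two, \emph{Math. Proc. Cambridge Philos. Soc.} 167 (2019), 249--284.

\bibitem{BL} Y. Bugeaud and M. Laurent, Exponents of Diophantine approximation and Sturmian continued fractions, \emph{Ann. Inst. Fourier} 55 (2005), 773--804.

\bibitem{Ca1} J. W. S. Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge Univ. Press, 1957.

\bibitem{Ca2} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

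\bibitem{Ch} Y. Cheung, Hausdorff dimension of the set of singular pairs, \emph{Ann. of Math.} 173 (2011), 127--167.

\bibitem{CC} Y. Cheung and N. Chevallier, Hausdorff dimension of singular vectors, \emph{Duke Math. J.} 165 (2016), 2273--2329.

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, A variational principle in the parametric geometry of numbers, \emph{Adv. Math.} 437 (2024), 109435.

\bibitem{DS} H. Davenport and W. M. Schmidt, Approximation to real numbers by algebraic integers, \emph{Acta Arith.} 15 (1969), 393--416.

\bibitem{Fa} K. Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, Wiley, 1990.

\bibitem{Ja} V. Jarn\'ik, Zum Khintchineschen ``\"Ubertragungssatz'', \emph{Trav. Inst. Math. Tbilissi} 3 (1938), 193--212.

\bibitem{Kh} A. Khintchine, \"Uber eine Klasse linearer diophantischer Approximationen, \emph{Rend. Circ. Mat. Palermo} 50 (1926), 170--195.

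\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, Singular vectors on manifolds and fractals, \emph{Israel J. Math.} 245 (2021), 589--613.

\bibitem{LR} S. Lozier and D. Roy, Simultaneous approximation to a real number and to its cube by rational numbers, \emph{Acta Arith.} 156 (2012), 39--73.

\bibitem{Po} A. Po\"els, Exponents of Diophantine approximation in dimension 2 for numbers of Sturmian type, \emph{Math. Z.} 294 (2020), 951--993.

\bibitem{R1} D. Roy, Approximation to real numbers by cubic algebraic integers I, \emph{Proc. London Math. Soc.} 88 (2004), 42--62.

\bibitem{R2} D. Roy, On two exponents of approximation related to a real number and its square, \emph{Canad. J. Math.} 59 (2007), 211--224.

\bibitem{R3} D. Roy, Rational approximation to real points on conics, \emph{Ann. Inst. Fourier} 63 (2013), 2331--2348.

\end{thebibliography}

\end{document}
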